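\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\T}{{\bf T}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cW}{{\cal W}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\diag}{\mathop{\rm diag}}
\newcommand{\osc}{\mathop{\rm osc}}
\newcommand{\st}[1]{\par\medskip\noindent{\sc #1.}\ }
\newcommand{\pf}[1]{\par\medskip\noindent\emph{Proof of #1.}\ }
\newcommand{\epf}{\hfill$\square$\par\medskip}
\title{Exact Exponents in Estimates for Functionals of It\^o Processes\\ and Pucci's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Statement of the problem and basic assumptions}

Fix a complete probability space with a filtration ${\cal F}_t$ and a $d_0$-dimensional Wiener process $W(t)$ relative to it. We deal with $n$-dimensional It\^o processes
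\begin{equation}\label{ito}
y(t)=x+\int_0^t f(r,\omega)\,dr+\int_0^t\beta(r,\omega)\,dW(r),\qquad a=\tfrac12\beta\beta^T .
\end{equation}
The vector $f$ and the $n\times d_0$ matrix $\beta$ are progressively measurable, and $|f|+|\beta|^2$ is locally integrable in time. No Markov structure and no continuity of the coefficients are assumed. Let $D\subset\R^n$ be a bounded open set containing $x$, and let $\tau$ be the first exit time of $y$ from $D$. Our subject is the functional
\begin{equation}\label{fun}
v=\E\int_0^{\tau\wedge T}\varphi(y(t),t)\,dt ,
\end{equation}
where $T>0$ and $\varphi$ is a nonrandom Borel function.

In [1], functionals of this kind were identified with solutions of boundary value problems for backward stochastic parabolic equations. This gave estimates in mean square over the initial point, with constants depending on derivatives of the coefficients. Estimates that use only bounds on the coefficients are due to Krylov [2, Chap.~2]. They have the form
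\begin{equation}\label{est}
|v|\le C\|\varphi\|_{L_p},
\end{equation}
with $p=n$ if $\varphi$ does not depend on $t$, and with $p=n+1$ in general. For the Wiener process it is enough that $p>n/2$ and $p>(n+2)/2$, respectively. For uniformly nondegenerate processes the exponents $n$ and $n+1$ can be lowered by a positive amount [3], [4], but the proofs do not give its exact value. The resulting unspecified exponent is still a basic parameter of the theory; see [5].

The exact range of $p$ in the time-independent case is the subject of a conjecture made by Pucci in 1966 [6], [7]. He stated it for the equivalent maximum principle for elliptic equations. It says that under the condition $a\ge\alpha(\tr a)I$ the estimate holds for
\[
p>\max\{n/2,\ n(1-(n-1)\alpha)\}.
\]
For $n=2$ the conjecture was proved by Astala, Iwaniec and Martin [8] by means of quasiconformal mappings. For $n\ge3$ the theory of Hessian equations gives the conjectured estimate when $p$ is an integer (Kuo and Trudinger [9]; see also [10]). To our knowledge the conjecture has remained open in every dimension $n\ge3$, and the exact exponent for time-dependent $\varphi$ has not been known even for $n=1$.

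We prove Pucci's conjecture in all dimensions, and we find the exact exponent in its parabolic counterpart. The results are stated in \S2. In \S3 the Morse inequalities are turned into integral inequalities for Hessians. In \S4 they are used to construct an analogue of the elementary symmetric function whose order $p$ is not an integer. This function gives an estimate for an auxiliary Bellman equation in \S5. The estimates of \S2 are deduced in \S6, and \S7 shows that their exponents cannot be improved.

We use the following notation. For symmetric $N\times N$ matrices, $b:A=\tr(bA)$ and $|A|^2=A:A$. The eigenvalues are numbered so that $\lambda_1(A)\ge\dots\ge\lambda_N(A)$. Their elementary symmetric functions are $\sigma_j(A)$, with $\sigma_0=1$. For $N\ge2$ and $0<\alpha\le1/N$ put
\[
\cA(N,\alpha)=\{b:\ \tr b=1,\ b\ge\alpha I\},\qquad p(N,\alpha)=N(1-(N-1)\alpha),
\]
\begin{equation}\label{pucci}
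M_\alpha(A)=\min_{b\in\cA(N,\alpha)}b:A=\alpha\tr A+(1-N\alpha)\lambda_N(A).
\end{equation}
Thus $1\le p(N,\alpha)<N$. The exponent $p$ is always finite, and $p'$ is its conjugate.

We treat two cases together. In the \emph{elliptic case} $N=n\ge2$, and in the \emph{parabolic case} $N=n+1\ge2$. In these two cases we set, respectively,
\[
\begin{array}{lll}
z=x,& \cD u=D^2_xu,& q(z)=|x|^2/2;\\[2pt]
z=(t,x),\quad& \cD u=\diag(u_t,D_x^2u),\quad& q(z)=t+|x|^2/2 .
\end{array}
\]
Then $\cD u$ is a symmetric $N\times N$ matrix and $\cD q=I$. Functions on the torus $\T=\R^N/\Z^N$ are identified with periodic functions on $\R^N$. The symbol $\cW$ denotes the set of Lipschitz functions $\psi$ on $\T$ for which the distribution $\cD\psi$ is a bounded function.

\section{Estimates of functionals and the maximum principle}

\st{Theorem 2.1} Let $n\ge2$, $0<\alpha\le1/n$, and
\[
p>\max\{n/2,\ p(n,\alpha)\}.
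\]
There is a constant $C=C(n,\alpha,p)$ such that the following assertions hold for every bounded open set $D$ of diameter $d$ and every Borel function $\varphi\in L_p(D)$.

a) Let $a(x)\in\cA(n,\alpha)$ be measurable, let $u\in W^2_{p,\rm loc}(D)\cap C(\overline D)$, and let $a:D^2u\ge-\varphi$ a.e. Then
\begin{equation}\label{abp}
\sup_Du\le\sup_{\partial D}u+Cd^{2-n/p}\|\varphi\|_{L_p(D)}.
\end{equation}

b) If in (\ref{ito}) $f=0$ and $a\ge\alpha(\tr a)I$, then
\begin{equation}\label{occ}
\E\int_0^\tau|\varphi(y(t))|\tr a(t)\,dt\le Cd^{2-n/p}\|\varphi\|_{L_p(D)}.
\end{equation}

c) If in (\ref{ito}) $a\ge\alpha(\tr a)I$, $K^{-1}\le\tr a\le K$, and $|f|\le K$, then (\ref{est}) holds with a constant depending only on $n,\alpha,p,K,T,d$.

\medskip
Assertion a) is Pucci's conjecture. The other usual measure of ellipticity is the ratio of the extreme eigenvalues. We find the exact exponent for it as well, provided the ratio is not too small.

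\st{Theorem 2.2} Let $n\ge2$ and $\Lambda\ge(n-1)^2$. Replace the condition $a\ge\alpha(\tr a)I$ in Theorem 2.1 by $\lambda_1(a)\le\Lambda\lambda_n(a)$, keeping $\tr a=1$ in assertion a). Then all assertions of that theorem hold for
\[
p>\frac{n\Lambda}{\Lambda+n-1},
\]
with constants depending on $\Lambda$ in place of $\alpha$.

\medskip
For time-dependent $\varphi$, Pucci's condition is imposed on the matrix of order $n+1$ that includes the coefficient of the time derivative.

\st{Theorem 2.3} Let $n\ge1$, $0<\alpha\le1/(n+1)$, and $\kappa>0$. Suppose that in (\ref{ito})
\begin{equation}\label{parcl}
\diag(\kappa,a)\ge\alpha(\kappa+\tr a)I,\qquad |f|\le K .
\end{equation}
If $p>\max\{(n+2)/2,\ p(n+1,\alpha)\}$, then for all Borel $\varphi$
\begin{equation}\label{kry}
\E\int_0^T|\varphi(y(t),t)|\,dt\le C\|\varphi\|_{L_p(\R^n\times(0,T))},
\end{equation}
where $C$ depends only on $n,\alpha,\kappa,p,K,T$.

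\st{Theorem 2.4} The bounds on $p$ in Theorems 2.1--2.3 are exact. If $p\ge1$ is less than or equal to the corresponding bound, then (\ref{abp}), (\ref{occ}), or (\ref{kry}), respectively, does not hold with a constant common to the whole class. This is so even for smooth nonrandom coefficients and $f=0$.

\st{Corollary 2.1} Consider the scalar processes (\ref{ito}) with $|f|\le K$ and $0<\beta_1\le|\beta|\le\beta_2$. Estimate (\ref{kry}) holds uniformly over these processes if and only if
\[
p>\max\Big\{\frac32,\ \frac{2\beta_2}{\beta_1+\beta_2}\Big\}.
\]

Indeed, the condition on $\beta$ is the same as the first condition in (\ref{parcl}) with $\kappa=\beta_1\beta_2/2$ and $\alpha=\beta_1/(\beta_1+\beta_2)$.

By duality, (\ref{occ}) and (\ref{kry}) say that the occupation measures of It\^o processes have densities in $L_{p'}$. The same bounds hold almost surely for the conditional expectations given ${\cal F}_s$ that were studied in [1]. To see this, start the process at time $s$ and apply the theorems under $\PP(\,\cdot\,|B)$, where $B\in{\cal F}_s$ is an arbitrary event of positive probability.

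For classes defined by two-sided bounds on the eigenvalues of $a$, we do not determine the exact exponent in two cases: the elliptic case with $\Lambda<(n-1)^2$, and the parabolic case with $n\ge2$.

\section{An integral form of the Morse inequalities}

For $0\le j\le N$ define
\[
H_j(A)=
\begin{cases}
(-1)^j\det A&\text{if $A$ has at most $j$ negative eigenvalues,}\\
0&\text{otherwise.}
\end{cases}
\]
These functions are continuous and positively homogeneous of degree $N$. For an invertible matrix $S$ we have $H_j(S^TAS)=(\det S)^2H_j(A)$. Also,
\begin{equation}\label{refl}
H_j(-A)=(-1)^{N+j}\det A+H_{N-j-1}(A),\qquad j<N.
\end{equation}

\st{Theorem 3.1} For $\psi\in\cW$, $c\in\R$, and $0\le j\le N$,
\begin{equation}\label{morse}
\int_\T H_j(cI+\cD\psi)\,dz\ge H_j(cI),\qquad
\int_\T\sigma_j(cI+\cD\psi)\,dz=\sigma_j(cI).
\end{equation}

\st{Lemma 3.1} Let $B\subset\R^N$ be an open ball. Let $U$ and $U_0$ be smooth in a neighborhood of $\overline B$, and let $U-U_0$ have compact support in $B$. Suppose that $D^2U_0$ is positive definite on $\overline B$ or negative definite on $\overline B$. Then
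\[
\int_BH_j(D^2U)\,dz\ge\int_BH_j(D^2U_0)\,dz,
\]
with equality for $j=N$.

\medskip
\v Sver\'ak [11] proved that $|\det A|$, restricted to the matrices of one given index, is quasiconvex on symmetric matrices. The $H_j$ are alternating sums of his functions. The same sums occur in Demailly's holomorphic Morse inequalities [12]. The change of variables that we use in the parabolic case is modeled on the parabolic normal mapping of Krylov and Tso [13].

\pf{Lemma 3.1} By (\ref{refl}) it is enough to treat the case $D^2U_0>0$.

First we extend $U_0$ from $\overline B$ to $\R^N$. Let $\zeta$ be a cutoff function that equals $1$ near $\overline B$ and is supported where $D^2U_0>0$. Let $\Theta$ be a smooth convex radial function of superlinear growth that vanishes on $\overline B$ and has positive definite Hessian outside $\overline B$. For large $L$ the function $\zeta U_0+L\Theta$ has positive definite Hessian everywhere. We denote it again by $U_0$ and put $U=U_0$ outside $B$.

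For $\eta\in\R^N$ the function $U_0(z)-\eta\cdot z$ has exactly one critical point, and its index is $0$. By Sard's theorem, for a.e.\ $\eta$ all critical points of $U(z)-\eta\cdot z$ are nondegenerate. They lie in a compact set, so there are finitely many. Let $c_i(\eta)$ be the number of those of index $i$.

For large $h$ the set $\{U-\eta\cdot z\le h\}$ contains all these points and coincides with the compact convex set $\{U_0-\eta\cdot z\le h\}$. It is therefore contractible. By Morse theory [14, \S\S3, 5] it also has the homotopy type of a cell complex with $c_i(\eta)$ cells of dimension $i$. The strong Morse inequalities thus read
\[
\sum_{i\le j}(-1)^{j-i}c_i(\eta)\ge(-1)^j,
\]
with equality for $j=N$.

Outside $B$ the two functions have the same critical points. Hence, if $c_i^B(\eta)$ counts only the critical points in $B$, then
\[
\sum_{i\le j}(-1)^{j-i}c_i^B(\eta)\ge(-1)^j\,{\bf 1}_{\nabla U_0(B)}(\eta),
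\]
again with equality for $j=N$. By the area formula, $\int c_i^B\,d\eta$ is the integral of $|\det D^2U|$ over the part of $B$ where $D^2U$ has index $i$. On that part $|\det D^2U|=(-1)^i\det D^2U$. Integration in $\eta$ gives the assertion. \epf

\pf{Theorem 3.1} We first show that for $c\ne0$ and $\psi\in C_0^\infty(\R^N)$
\begin{equation}\label{comp}
\int_{\R^N}[H_j(cI+\cD\psi)-H_j(cI)]\,dz\ge0,
\end{equation}
with equality for $j=N$. In the elliptic case this is Lemma 3.1 with $U_0=cq$.

In the parabolic case take $L>0$ and put $w=cq+\psi$. On the half-space $\{(r,X):r>0,\ X\in\R^n\}$ define
\[
U(r,X)=r\,w(t,x),\qquad t=L^{-1}\ln r,\quad x=X/r .
\]
Direct differentiation gives $D^2U=rS^T(\cD_Lw)S$, where
\[
\cD_Lw=\begin{pmatrix}w_t+L^{-1}w_{tt}&L^{-1/2}(\nabla_xw_t)^T\\ L^{-1/2}\nabla_xw_t&D_x^2w\end{pmatrix},
\qquad
S\binom{r'}{X'}=\frac1r\binom{L^{-1/2}r'}{X'-xr'} .
\]
Since $(\det S)^2=L^{-1}r^{-2N}$ and $dr\,dX=Lr^N\,dt\,dx$, we have
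\[
H_j(D^2U)\,dr\,dX=H_j(\cD_Lw)\,dt\,dx .
\]
Define $U_0$ in the same way from $cq$. Its Hessian is definite, because $\cD_L(cq)=cI$. The support of $U-U_0$ is compact, so it lies in an open ball whose closure is contained in the half-space. Lemma 3.1 gives (\ref{comp}) with $\cD_L$ in place of $\cD$. It remains to let $L\to\infty$.

Now let $\psi$ be smooth and periodic, and let $\zeta\in C_0^\infty((0,1)^N)$, $0\le\zeta\le1$. Put $z_\varepsilon=x/\varepsilon$ in the elliptic case and $z_\varepsilon=(t/\varepsilon^2,x/\varepsilon)$ in the parabolic case. Then
\[
\cD[\varepsilon^2\zeta(z)\psi(z_\varepsilon)]=\zeta(z)(\cD\psi)(z_\varepsilon)+O(\varepsilon).
\]
Apply (\ref{comp}) to $\varepsilon^2\zeta(z)\psi(z_\varepsilon)$. Let $\varepsilon\to0$, and then let $\zeta$ tend to the indicator of the cube. This gives the first relation in (\ref{morse}), with equality for $j=N$. It extends to $\psi\in\cW$ by mollification and bounded convergence, and to $c=0$ by continuity.

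In particular, $\int_\T\det((c+s)I+\cD\psi)\,dz=(c+s)^N$ for all $s$. Comparing the coefficients of the powers of $s$ gives the second relation. \epf

\section{Symmetric functions of noninteger order}

In this section and the next, $p\in(1,N)$ is not an integer, and $k=[p]$. Thus $1\le k\le N-1$. Consider the cone
\[
\Gamma_k=\{A:\ \sigma_1(A)>0,\dots,\sigma_k(A)>0\}.
\]
It is an open convex cone containing the positive definite matrices (G\aa rding [15]).

The polynomial $s\mapsto\sigma_k(A-sI)$ is a constant multiple of the derivative of order $N-k$ of the characteristic polynomial of $A$. Hence all its roots are real. Let $\xi(A)$ be the smallest one. Then $\Gamma_k=\{\xi>0\}$ and $\partial\Gamma_k=\{\xi=0\}$. By Rolle's theorem, $\lambda_k(A)\ge\xi(A)$.

For $s>0$ put
\begin{equation}\label{F}
F(A,s)=\sum_{j=0}^N\frac{(-1)^{k-j}}{p-j}\,\sigma_j(A)\,s^{p-j},
\end{equation}
and for $A\in\Gamma_k$ put
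\[
G(A)=F(A,\lambda_k(A)).
\]
The function $G$ is continuous on $\Gamma_k$ and homogeneous of degree $p$. We have
\begin{equation}\label{Fs}
\frac{\partial F}{\partial s}(A,s)=(-1)^ks^{p-N-1}\prod_{i=1}^N(s-\lambda_i(A)).
\end{equation}
This derivative is nonnegative for $s\in[\lambda_{k+1},\lambda_k]$ and nonpositive for $s\in[\lambda_k,\lambda_{k-1}]$, where $\lambda_0=+\infty$. Therefore
\begin{equation}\label{max}
G(A)\ge F(A,s)\quad\text{if } s>0,\ \ \lambda_{k+1}(A)\le s\le\lambda_{k-1}(A).
\end{equation}

Define $\alpha_p=(N-p)/(N(N-1))$, so that $p(N,\alpha_p)=p$. By (\ref{pucci}),
\begin{equation}\label{Map}
N\,M_{\alpha_p}(A)=(N-p)\,\frac{\lambda_1+\dots+\lambda_{N-1}}{N-1}+p\,\lambda_N .
\end{equation}

\st{Theorem 4.1} We have $G(I)>0$. For $A\in\Gamma_k$ the following assertions hold:

a) $G(A)\le C|A|^k\xi(A)^{p-k}$, where $C=C(N,p)$;

b) if $G(A)>0$, then $M_{\alpha_p}(A)>0$.

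\medskip
Put $G_+=\max(G,0)$ on $\Gamma_k$ and $G_+=0$ on $\partial\Gamma_k$. By Theorem 4.1, $G_+$ is continuous on $\overline\Gamma_k$ and $G_+(A)\le C|A|^p$. Moreover, $G_+$ vanishes on the boundary of the closed convex cone
\[
\Sigma_p=\{A\in\overline\Gamma_k:\ M_{\alpha_p}(A)\ge0\}.
\]
This cone contains all nonnegative definite matrices.

\st{Theorem 4.2} Let $\psi\in\cW$, $c>0$, and $cI+\cD\psi\in\overline\Gamma_k$ a.e. Then
\[
\int_\T G_+(cI+\cD\psi)\,dz\ge c^p\,G(I).
\]

\st{Lemma 4.1} If $p>p(N,\alpha)$, then $M_\alpha(A)\ge\delta|A|$ on $\Sigma_p$, where $\delta=\delta(N,\alpha,p)>0$.

\medskip
By (\ref{F}), $(p-k)G\to\sigma_k$ as $p\downarrow k$, and $(k+1-p)G\to\sigma_{k+1}$ as $p\uparrow k+1$. Thus $G$ interpolates between the Hessian operators used in [9]; for their connection with quasiconvexity see [16]. For $N=2$, $G$ is a multiple of Burkholder's function [17] restricted to $\Gamma_1$. The idea of writing that function as an integral over dilations of a function of \v Sver\'ak type appears in [18].

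\pf{Theorem 4.1} We begin with a). Let $\chi_m(s)$, $k\le m\le N$, be the derivative of order $N-m$ of $\det(sI-A)$. Then
\[
\chi_m(s)=(-1)^m(N-m)!\,\sigma_m(A-sI).
\]
This polynomial has a positive leading coefficient and $m$ real roots. Let $r_m$ be its $k$th largest root, counting multiplicities. Thus $r_N=\lambda_k(A)$ and $r_k=\xi(A)>0$. Let $m>k$. By interlacing, $r_m\ge r_{m-1}$, and $r_m$ does not exceed the $(k-1)$th largest root of $\chi_{m-1}$ if $k\ge2$. Consequently,
\begin{equation}\label{sign}
(-1)^k\chi_{m-1}\le0\quad\text{on }[r_{m-1},r_m]\ \text{ if } r_{m-1}<r_m .
\end{equation}

Write $\chi_m(s)=\sum_i\chi_{m,i}s^i$ and define, for $s>0$,
\[
F_m(s)=(-1)^k\sum_i\frac{\chi_{m,i}\,s^{i+p-m}}{i+p-m}.
\]
Then $F_N(s)=F(A,s)$ and $F_m'(s)=(-1)^k\chi_m(s)s^{p-m-1}$. Since $\chi_{m-1}=\chi_m'$, a termwise comparison gives
\[
(m-p)F_m(s)=F_{m-1}(s)-(-1)^k\chi_m(s)s^{p-m},\qquad m>k.
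\]
Take $s=r_m$ and use (\ref{sign}). We obtain
\[
(m-p)F_m(r_m)=F_{m-1}(r_m)\le F_{m-1}(r_{m-1}).
\]
All the factors $m-p$ with $m>k$ are positive. Iterating, and using $p>k$ in the last step, we find
\[
G(A)\prod_{m=k+1}^N(m-p)\le F_k(r_k)=(N-k)!\int_0^{\xi(A)}\sigma_k(A-sI)\,s^{p-k-1}\,ds .
\]
Since $\xi(A)\le|A|$, this proves a).

The proof of b) has three steps.

\emph{Step 1.} We compute $G$ at the matrices $\diag(\mu,\dots,\mu,\nu)\in\Gamma_k$ with $\nu\le\mu$. Here $\lambda_k=\mu>0$ and
\[
\sigma_j=\binom{N-1}{j}\mu^j+\binom{N-1}{j-1}\mu^{j-1}\nu .
\]
We use the partial fraction identity
\[
\sum_{j=0}^m\frac{(-1)^j}{p-j}\binom mj=\frac{(-1)^mm!}{p(p-1)\cdots(p-m)}
\]
with $m=N-1$, once for $p$ and once for $p-1$. The product $p(p-1)\cdots(p-N)$ has the sign $(-1)^{N-k}$. Hence
\begin{equation}\label{rad}
G(\diag(\mu,\dots,\mu,\nu))=\frac{(N-1)!\,\mu^{p-1}}{|p(p-1)\cdots(p-N)|}\,\big[(N-p)\mu+p\nu\big].
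\end{equation}
In particular, $G(I)>0$.

\emph{Step 2.} Let $A=\diag(\lambda_1,\dots,\lambda_N)\in\Gamma_k$ and $G(A)>0$. Fix $s=\lambda_k$, regard $F(A,s)$ as a function of the diagonal entries, and denote its partial derivatives by $\partial_iF$. We claim that
\begin{equation}\label{schur}
(\lambda_i-\lambda_j)(\partial_iF-\partial_jF)\le0\quad\text{for all }i,j .
\end{equation}
Let $\lambda_i>\lambda_j$. As a function of these two entries, $F$ has the form
\[
e_0+e_1(\lambda_i+\lambda_j)+e_2\lambda_i\lambda_j .
\]
The left-hand side of (\ref{schur}) equals $-e_2(\lambda_i-\lambda_j)^2$. So it suffices to show that $e_2>0$.

If $k=1$, then $p<2$ and $s=\lambda_1$. In this case (\ref{F}) gives
\[
e_2=\int_s^\infty r^{p-3}\prod_{l\ne i,j}\Big(1-\frac{\lambda_l}r\Big)\,dr>0 .
\]

Let $k\ge2$, and suppose that $e_2\le0$. For $h\ge0$ let $A_h$ be obtained from $A$ by replacing $\lambda_i,\lambda_j$ with $\lambda_i+h,\lambda_j-h$. The sum of these two entries is constant and their product decreases in $h$. Hence $F(A_h,s)\ge F(A,s)=G(A)$.

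The matrix $A$ has at most $k-1$ eigenvalues greater than $s$, and at least $k$ eigenvalues greater than or equal to $s$. Only one entry has been raised and only one has been lowered. Therefore $\lambda_{k+1}(A_h)\le s\le\lambda_{k-1}(A_h)$. By (\ref{max}),
\[
G(A_h)\ge G(A)>0\quad\text{as long as }A_h\in\Gamma_k .
\]
By a), the path $A_h$ then cannot reach $\partial\Gamma_k$, so it stays in $\Gamma_k$ for all $h$. But $\sigma_2(A_h)=\sigma_2(A)-h(\lambda_i-\lambda_j)-h^2$ is negative for large $h$. This contradiction proves (\ref{schur}).

\emph{Step 3.} Let $A$ be as in Step 2, and let $\mu$ be the arithmetic mean of $\lambda_1,\dots,\lambda_{N-1}$. Put
\[
A'=\diag(\mu,\dots,\mu,\lambda_N),\qquad A(\theta)=(1-\theta)A+\theta A',\quad 0\le\theta\le1 .
\]
The matrix $A'$ is an average of matrices obtained from $A$ by permuting the diagonal entries. Hence $A(\theta)\in\Gamma_k$. The order of the entries is preserved along the path, so $\lambda_k(A(\theta))$ is affine in $\theta$. By (\ref{Fs}), $\partial F/\partial s=0$ at $s=\lambda_k(A(\theta))$. Therefore
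\[
\frac d{d\theta}G(A(\theta))=\sum_{i<N}(\mu-\lambda_i)\,\partial_iF
=-\frac1{N-1}\sum_{i<j<N}(\lambda_i-\lambda_j)(\partial_iF-\partial_jF),
\]
where the derivatives of $F$ are taken at $(A(\theta),\lambda_k(A(\theta)))$.

For $\theta<1$ the differences of the first $N-1$ entries of $A(\theta)$ are $(1-\theta)(\lambda_i-\lambda_j)$. So Step 2, applied to $A(\theta)$, shows that the last expression is nonnegative whenever $G(A(\theta))>0$. It follows that $G(A')\ge G(A)>0$. Now (\ref{rad}) and (\ref{Map}) give $M_{\alpha_p}(A)>0$. \epf

\pf{Theorem 4.2} By the definition of $H_{N-k}$,
\[
H_{N-k}(A-sI)=(-1)^k\,{\bf 1}_{\{s<\lambda_k(A)\}}\prod_{i=1}^N(s-\lambda_i(A)).
\]
Together with (\ref{Fs}), this gives, for $A\in\Gamma_k$ and $0<\varepsilon\le\lambda_k(A)$,
\begin{equation}\label{rep}
G(A)=F(A,\varepsilon)+\int_\varepsilon^\infty H_{N-k}(A-sI)\,s^{p-N-1}\,ds .
\end{equation}

Take $A=(c+\varepsilon)I+\cD\psi$. This matrix is bounded, and $\lambda_k(A)\ge\xi(A)\ge\varepsilon$ a.e. Integrate (\ref{rep}) over $\T$. The first term is a linear combination of the $\sigma_j(A)$, so by Theorem 3.1 its integral equals $F((c+\varepsilon)I,\varepsilon)$. By the same theorem, for every $s$ the integral of $H_{N-k}(A-sI)$ is at least $H_{N-k}((c+\varepsilon-s)I)$. Using (\ref{rep}) once more, for the matrix $(c+\varepsilon)I$, we obtain
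\[
\int_\T G((c+\varepsilon)I+\cD\psi)\,dz\ge G((c+\varepsilon)I).
\]
Replace $G$ by $G_+$ on the left and let $\varepsilon\to0$. \epf

\pf{Lemma 4.1} On $\Sigma_p$ we have $\tr A\ge0$ and $(1-N\alpha_p)\lambda_N\ge-\alpha_p\tr A$. Since $1-N\alpha_p>0$, it follows that
\begin{equation}\label{trace}
|A|\le C\tr A\quad\text{on }\Sigma_p .
\end{equation}
The hypothesis means that $\alpha_p<\alpha\le1/N$. The function $M_\alpha$ is affine in $\alpha$, and $M_{1/N}(A)=\tr A/N$. Hence $M_\alpha(A)=\theta M_{\alpha_p}(A)+(1-\theta)\tr A/N$ with $0\le\theta<1$, and (\ref{trace}) gives the assertion. \epf

\section{Solvability of an auxiliary Bellman equation}

Let $\cA$ be a nonempty compact set of nonnegative definite matrices of trace $1$. Put $M(A)=\min_{b\in\cA}b:A$. Then $M(A+cI)=M(A)+c$. We assume that, for some $\delta>0$,
\begin{equation}\label{hyp}
M(A)\ge\delta|A|\quad\text{for all }A\in\Sigma_p .
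\end{equation}

\st{Theorem 5.1} There is a constant $C_0=C_0(N,p,\delta)$ with the following property. Let $g\in C^\infty(\T)$, $g\ge0$, $g\not\equiv0$, and put $c=C_0\|g\|_{L_p(\T)}$. Then there is $\psi\in C^\infty(\T)$ such that
\begin{equation}\label{bell}
M(\cD\psi)\ge g+\psi,\qquad cI+\cD\psi\in\Sigma_p,\qquad -2c\le\max\psi\le0 .
\end{equation}

\pf{Theorem 5.1} We use Perron's method. For the moment $c>0$ is arbitrary. Let $\Sigma_p^*$ be the cone dual to $\Sigma_p$. Its elements are nonnegative definite. Call a continuous function $\psi$ on an open set a \emph{subsolution} if, in the sense of distributions,
\begin{equation}\label{sub}
b:\cD\psi-\psi\ge g\quad(b\in\cA),\qquad b':(cI+\cD\psi)\ge0\quad(b'\in\Sigma_p^*).
\end{equation}
This is a local property. It is preserved under convex combinations and uniform limits. A mollification of a subsolution satisfies (\ref{sub}) pointwise, with $g$ mollified in the same way.

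The maximum of two subsolutions is a subsolution. To check this, mollify both functions and replace the maximum by a smooth convex approximation whose partial derivatives are nonnegative and add up to $1$. The operator $\cD$ applied to the result gives a convex combination of the two matrices plus a nonnegative definite matrix. One then passes to the limit.

The constant $-\max g$ is a periodic subsolution. Every periodic subsolution is nonpositive, as one sees at a maximum point of its mollification. Let $\Psi$ be the pointwise supremum of all periodic subsolutions.

\emph{Step 1: $\Psi$ is a subsolution and $\Psi\in\cW$.} Let $L$ bound the norms of the first and second derivatives of $g$. If $\psi$ is a periodic subsolution, so is $\psi(\cdot+h)-L|h|$ for every $h\in\R^N$. Hence $\Psi$ is Lipschitz. The periodic subsolutions form an upward directed family of continuous functions with a continuous supremum. By compactness of $\T$, $\Psi$ is a uniform limit of its members. Thus $\Psi$ is a subsolution.

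The function $\frac12[\Psi(\cdot+h)+\Psi(\cdot-h)]-L|h|^2$ is also a subsolution, so it does not exceed $\Psi$. This gives $D_x^2\Psi\le2LI$ in the sense of distributions. On the other hand, $I\in\Sigma_p^*$, so $\tr(cI+\cD\Psi)\ge0$. In the parabolic case $\Psi_t$ is bounded. Hence in both cases $\Delta_x\Psi$ is bounded below, and therefore $D_x^2\Psi$ is bounded. Thus $\Psi\in\cW$, and a.e.
\[
M(\cD\Psi)\ge g+\Psi,\qquad cI+\cD\Psi\in\Sigma_p .
\]

\emph{Step 2: at a.e.\ point at least one of the following relations holds:}
\begin{equation}\label{alt}
M(\cD\Psi)=g+\Psi,\qquad cI+\cD\Psi\in\partial\Sigma_p .
\end{equation}
We write the argument for the parabolic case. In the elliptic case one omits $t$.

By interpolation, $\nabla_x\Psi$ is continuous. Let $z_0=(t_0,x_0)$ be a Lebesgue point of $\cD\Psi$ with respect to the cylinders
\[
Q_r=\{|x-x_0|<r,\ |t-t_0|<r^2\}.
\]
Let $P$ be the Taylor polynomial of $\Psi$ at $z_0$, linear in $t$ and quadratic in $x$, with $\cD P\equiv\cD\Psi(z_0)$. The functions $r^{-2}(\Psi-P)(t_0+r^2t,x_0+rx)$ vanish at the origin together with their gradients in $x$. Their matrices $\cD$ are uniformly bounded and tend to zero locally in $L_1$ as $r\to0$. By compactness these functions tend to zero locally uniformly. Hence $\Psi-P=o(r^2)$ on $\overline Q_r$.

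Suppose that at $z_0$ we have $M(\cD\Psi)>g+\Psi$ and that $cI+\cD\Psi$ lies in the interior of $\Sigma_p$. Put
\[
P_r=P+\eta\big(r^2/2-|x-x_0|^2-r^{-2}(t-t_0)^2\big).
\]
On $Q_r$ we have $|\cD P_r-\cD\Psi(z_0)|\le C\eta$. Fix a small $\eta>0$. For all small $r$, the function $P_r$ is a subsolution in $Q_r$, is smaller than $\Psi$ near $\partial Q_r$, and is larger than $\Psi$ at $z_0$. Replace $\Psi$ by $\max(\Psi,P_r)$ in $Q_r$, and repeat this periodically. We obtain a periodic subsolution that exceeds $\Psi$ at $z_0$, which is impossible. This proves (\ref{alt}).

\emph{Step 3: the estimate.} Put $A=cI+\cD\Psi$. Where $A\in\partial\Sigma_p$, we have $G_+(A)=0$. At almost every other point, (\ref{alt}) and (\ref{hyp}) give
\[
\delta|A|\le M(A)=g+\Psi+c .
\]
Suppose that $\max\Psi\le-c$. Then $G_+(A)\le C\delta^{-p}g^p$ a.e., and Theorem 4.2 yields
\[
c^pG(I)\le C\delta^{-p}\int_\T g^p\,dz .
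\]
This is false for $c=C_0\|g\|_{L_p(\T)}$ if $C_0=C_0(N,p,\delta)$ is large enough. For this $c$ we therefore have $\max\Psi>-c$.

Let $\Psi_\varepsilon$ and $g_\varepsilon$ be mollifications of $\Psi$ and $g$. For small $\varepsilon$ the function $\psi=\Psi_\varepsilon-\max|g-g_\varepsilon|$ satisfies (\ref{bell}). \epf

\section{Derivation of the estimates for functionals}

The next lemma is the only place where the condition $p>n/2$ is used. Its proof is a comparison with a radial solution, as in the H\"older estimate for $k$-convex functions in [19].

\st{Lemma 6.1} In the elliptic case let $p>n/2$. Then the function $\psi$ of Theorem 5.1 satisfies $\min\psi\ge-C_1c$, where $C_1=C_1(n,p)$.

\pf{Lemma 6.1} Put $\gamma=2-n/p\in(0,1)$. The eigenvalues of $D^2|x|^\gamma$ are $\gamma|x|^{\gamma-2}(1,\dots,1,\gamma-1)$. By (\ref{Map}), $M_{\alpha_p}(D^2|x|^\gamma)=0$ for $x\ne0$.

After a translation, $\psi$ attains its minimum at the origin. Put $V(x)=\psi(x)-\psi(0)+c|x|^2$. Then $M_{\alpha_p}(D^2V)\ge c>0$. For $R>0$ the difference
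\[
V(x)-(\osc\psi+cR^2)(|x|/R)^\gamma
\]
is nonpositive at the origin and on the sphere $|x|=R$. It has no local maximum in $0<|x|<R$, because $M_{\alpha_p}$ is monotone. Hence it is nonpositive in the ball.

Take $R=2^{1/\gamma}\sqrt n$, and evaluate at a maximum point of $\psi$ with $|x|\le\sqrt n$. We get $\osc\psi\le\frac12(\osc\psi+cR^2)$, that is, $\osc\psi\le cR^2$. It remains to recall that $\max\psi\ge-2c$. \epf

\pf{Theorem 2.1} By translation and scaling we may assume that $0\in D$ and $d=1/4$. Then $\overline D$ lies inside one period cell. Choose a noninteger $p_1$ such that
\[
\max\{n/2,p(n,\alpha)\}<p_1<\min\{p,n\}.
\]
By Lemma 4.1, the class $\cA=\cA(n,\alpha)$ satisfies (\ref{hyp}) with $p_1$ in place of $p$.

Let $g\ge0$, $g\not\equiv0$, be smooth and periodic. Apply Theorem 5.1 and Lemma 6.1 with the exponent $p_1$, and put $w=\psi+C_1c|x|^2/2$. Since $\|g\|_{L_{p_1}(\T)}\le\|g\|_{L_p(\T)}$, we obtain
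\begin{equation}\label{barrier}
b:D^2w\ge g\quad\text{for all }b\in\cA,\qquad \osc_{\overline D}w\le C\|g\|_{L_p(\T)} .
\end{equation}

To prove a), take an open set $D'$ with $\overline{D'}\subset D$. Let $u_\varepsilon$ be a mollification of $u$. The function
\[
h=\max\Big\{0,\,-\max_{b\in\cA}b:D^2u_\varepsilon\Big\}
\]
is continuous on $\overline{D'}$, and $h\le|\varphi|+|D^2u_\varepsilon-D^2u|$ a.e. Choose a smooth periodic $g>0$ such that $g>h$ on $\overline{D'}$ and $\|g\|_{L_p(\T)}\le\|h\|_{L_p(\overline{D'})}+\varepsilon$.

By (\ref{barrier}), at each point of $D'$ there is $b\in\cA$ with $b:D^2(u_\varepsilon+w)>0$. Hence $u_\varepsilon+w$ has no maximum inside $D'$, and
\[
\sup_{D'}u_\varepsilon\le\sup_{\partial D'}u_\varepsilon+C\big(\|\varphi\|_{L_p(D)}+\|D^2u_\varepsilon-D^2u\|_{L_p(\overline{D'})}+\varepsilon\big).
\]
Let $\varepsilon\to0$, and then let $D'$ exhaust $D$. This gives (\ref{abp}).

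To prove b), note that $a(t):D^2w\ge g\tr a(t)$ by (\ref{barrier}). It\^o's formula for $w(y(t))$, with a localizing sequence of stopping times, gives
\[
\E\int_0^\tau g(y(t))\tr a(t)\,dt\le\osc_{\overline D}w\le C\|g\|_{L_p(\T)} .
\]
The left-hand side is the integral of $g$ with respect to a measure on $D$. The inequality holds for all smooth $g\ge0$. Hence this measure has a density whose norm in $L_{p'}(D)$ is at most $C$. This is (\ref{occ}).

To prove c), observe that $\beta^T(\beta\beta^T)^{-1}f$ is bounded. By Girsanov's theorem there is an equivalent measure $\widetilde\PP$ under which $y$ is, on $[0,T]$, a process (\ref{ito}) with zero drift and the same $\beta$. All moments of $Z=d\PP/d\widetilde\PP$ are bounded in terms of $n,\alpha,K,T$. Choose $m>1$ so that $p/m$ still satisfies the hypothesis of the theorem. By H\"older's inequality,
\begin{equation}\label{girs}
\E\int_0^{\tau\wedge T}|\varphi|\,dt\le\big(T\,\widetilde\E Z^{m'}\big)^{1/m'}\Big(\widetilde\E\int_0^{\tau\wedge T}|\varphi|^m\,dt\Big)^{1/m}.
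\end{equation}
It remains to apply b) to $|\varphi|^m$ with the exponent $p/m$. \epf

\pf{Theorem 2.2} Put $\alpha=1/(\Lambda+n-1)$. Then
\[
p(n,\alpha)=\frac{n\Lambda}{\Lambda+n-1}\ge n-1\ge\frac n2 .
\]
Choose $p_1$ with $p(n,\alpha)<p_1<\min\{p,n\}$. Then $[p_1]=n-1$, so every $A\in\Sigma_{p_1}$ has $\lambda_{n-1}(A)\ge0$.

Let $\cA$ consist of the matrices $b$ with $\tr b=1$ and $\lambda_1(b)\le\Lambda\lambda_n(b)$. For such $b$ we have $\lambda_n(b)\ge1/(n\Lambda)$. Let $A\in\Sigma_{p_1}$. If $\lambda_n(A)\ge0$, then $b:A\ge\lambda_n(b)\tr A$. If $\lambda_n(A)<0$, then
\[
b:A\ge\lambda_n(b)\big[\lambda_1(A)+\dots+\lambda_{n-1}(A)+\Lambda\lambda_n(A)\big]=\lambda_n(b)\,\alpha^{-1}M_\alpha(A).
\]
By (\ref{trace}) and Lemma 4.1, the class $\cA$ satisfies (\ref{hyp}) with the exponent $p_1$. The proof of Theorem 2.1 now applies without change. \epf

\pf{Theorem 2.3} A linear change of time reduces the problem to $\kappa=1$. By (\ref{parcl}), the matrix $a$ is bounded and uniformly positive definite. As in (\ref{girs}), we may therefore assume that $f=0$.

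Let $N=n+1$. Choose $\varepsilon>0$ and a noninteger $p_1$ such that
\[
p(N,\alpha')<p_1<\min\{p,N\},\qquad\text{where }\alpha'=\alpha/(1+\varepsilon^2/2).
\]
Let $g\ge0$, $g\not\equiv0$, be smooth and periodic in $(t,x)$. Apply Theorem 5.1 in the parabolic case, with the class $\cA(N,\alpha')$ and the exponent $p_1$. We obtain $\psi$ and $c\le C\|g\|_{L_p(\T)}$.

\emph{Step 1: a bound for $\psi$ in the mean.} The function $\widetilde\psi=\max\psi-\psi$ is nonnegative. By periodicity it vanishes at some point $(t_0,x_0)$ with $-2\le t_0\le-1$. Since $\tr(cI+\cD\psi)\ge0$, we have $\widetilde\psi_t+\Delta\widetilde\psi\le Nc$. Hence the average of $\widetilde\psi(0,\cdot)$ against the heat kernel with center $x_0$ and time $|t_0|$ is at most $2Nc$. On a unit cube centered at $x_0$ this kernel is bounded below by a constant depending only on $n$. Since $\max\psi\ge-2c$, we get
\begin{equation}\label{mean}
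-\int_{[0,1]^n}\psi(0,x)\,dx\le Cc .
\end{equation}

\emph{Step 2: a coupling.} Enlarge the probability space by a random vector $\zeta$, uniformly distributed in $[0,1]^n$, and a scalar Wiener process $B$. We take them independent of each other and of the original space, with $\zeta$ known at time $0$. Let $\vartheta$ be the first zero of $|\zeta|+\varepsilon B(t)$, and put
\[
Y(t)=y(t)+e\,\big(|\zeta|+\varepsilon B(t\wedge\vartheta)\big),\qquad e=\zeta/|\zeta| .
\]
Then $Y(0)$ is uniformly distributed modulo $\Z^n$, and $Y(t)=y(t)$ for $t\ge\vartheta$. The event $\{\vartheta\le1\}$ is independent of $y$. Its probability is a positive number depending only on $n$ and $\varepsilon$.

The process $Y$ has zero drift, and its matrix $a$ is $a'=a+\frac12\varepsilon^2ee^T{\bf 1}_{\{t<\vartheta\}}$. Put $\ell=1+\tr a'$. By (\ref{parcl}),
\[
\ell^{-1}\diag(1,a')\in\cA(N,\alpha'),\qquad 1\le\ell\le1/\alpha' .
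\]
So (\ref{bell}) gives $\psi_t+a':D^2_x\psi-\ell\psi\ge\ell g\ge g$. Apply It\^o's formula to $\psi(t,Y(t))\exp(-\int_0^t\ell\,dr)$, and use $\psi\le0$ and (\ref{mean}). We obtain
\[
e^{-2/\alpha'}\,\E\int_0^2g(t,Y(t))\,dt\le-\E\psi(0,Y(0))\le Cc .
\]
Restricting the expectation to the event $\{\vartheta\le1\}$, we find
\begin{equation}\label{per}
\E\int_1^2g(t,y(t))\,dt\le C\|g\|_{L_p(\T)} .
\end{equation}
By uniform approximation this holds for all continuous periodic $g\ge0$.

\emph{Step 3: summation.} Let $\varphi\ge0$ be continuous, with compact support in $\R^n\times(1,2)$. Let $g^p$ be the sum of all integer translates of $\varphi^p$. Then $g\ge\varphi$ and $\|g\|_{L_p(\T)}=\|\varphi\|_{L_p}$. So (\ref{per}) bounds $\E\int_1^2\varphi(y(t),t)\,dt$ by $C\|\varphi\|_{L_p}$. As before, this bound extends to all Borel $\varphi\ge0$.

The process $h^{-1/2}y(ht)$ belongs to the same class as $y$. Hence, for every $h>0$,
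\[
\E\int_h^{2h}|\varphi(y(t),t)|\,dt\le Ch^{1-(n+2)/(2p)}\|\varphi\|_{L_p(\R^n\times(h,2h))}.
\]
The power of $h$ is positive. Summing over $h=2^{-j}T$, $j\ge1$, gives (\ref{kry}). \epf

\section{On the exactness of the exponents}

The elliptic example below is the classical radial one, which underlies Pucci's conjecture. The parabolic example is a staircase laminate; this device is due to Faraco [20].

\pf{Theorem 2.4} A multiple of the identity matrix belongs to each of our classes. The Green function of the Laplacian in a ball is not in $L_{p'}$ for $p\le n/2$. The heat kernel is not in $L_{p'}(\R^n\times(0,T))$ for $p\le(n+2)/2$. It remains to consider the case in which $p_*=p(N,\alpha)$ exceeds these bounds. Our functions $\varphi$ will be supported in a fixed bounded set, so it is enough to treat $p=p_*$.

\emph{The elliptic case.} Let $D$ be the unit ball, $\gamma=2-n/p_*\in(0,1)$, and
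\[
a(x)=\alpha I+(1-n\alpha)\,xx^T/|x|^2 .
\]
This matrix belongs to $\cA(n,\alpha)$. For $\alpha=1/(\Lambda+n-1)$ it also belongs to the class of Theorem 2.2. For radial functions,
\[
a:D^2u=\frac{p_*}n\Big(u''+\frac{1-\gamma}r\,u'\Big),\qquad r=|x| .
\]
Let $\varphi\in C_0^\infty(0,1)$, $\varphi\ge0$. The equation $a:D^2u=-\varphi(|x|)$ has a smooth radial solution that is constant near the origin and vanishes on $\partial D$. It satisfies
\[
u(0)=\frac n{\gamma p_*}\int_0^1r^{1-\gamma}(1-r^\gamma)\varphi(r)\,dr .
\]
With respect to Lebesgue measure in $D$, the kernel behaves near the origin like $|x|^{2-\gamma-n}=|x|^{-n/p_*'}$. This function is not in $L_{p_*'}$. Hence $u(0)/\|\varphi\|_{L_{p_*}(D)}$ can be arbitrarily large.

In the ball where $u$ is constant, we can make $a$ smooth by taking a convex combination with $I/n$. For the diffusion with this matrix, started at the origin, It\^o's formula gives $u(0)=\E\int_0^\tau\varphi(|y(t)|)\,dt$. Thus both (\ref{abp}) and (\ref{occ}) fail.

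\emph{The parabolic case.} By scaling we may take $\kappa=T=1$. Let $Q=(0,1)\times\{|x|<1\}$. We first construct $u=q+\psi$, with $\psi\in C_0^\infty(Q)$, such that
\begin{equation}\label{small}
\int_Q\max\{M_\alpha(\cD u),0\}^p\,dz
\end{equation}
is as small as we wish.

We use the following splitting operation. Let $O$ be a bounded open set, and let $A=\theta A'+(1-\theta)A''$, where $A'$ and $A''$ are diagonal and differ in one entry. For any $\eta>0$ there is $\psi\in C_0^\infty(O)$ with two properties:

(i) $A+\cD\psi$ stays within distance $\eta$ of the segment $[A',A'']$;

(ii) $A+\cD\psi$ equals $A'$ and $A''$ on open sets of measure at least $(\theta-\eta)|O|$ and $(1-\theta-\eta)|O|$, respectively.

To obtain $\psi$, multiply $h^2\phi(x_i/h)$ or $h\phi(t/h)$ by a cutoff function that equals $1$ on most of $O$, and take $h$ small. Here $\phi$ is smooth and periodic. Its derivative $\phi''$, respectively $\phi'$, lies between the two required values and equals one of them outside a small part of the period.

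Put $\mu=(N-1)\alpha/(1-(N-1)\alpha)$, so that $p=p_*=N/(1+\mu)$. Take a small $\varepsilon>0$ and a number $\rho>1$ close to $1$, and set
\[
\nu=\mu-\varepsilon,\qquad\theta=\frac{1+\nu}{\rho+\nu}.
\]
Then $1=\theta\rho+(1-\theta)(-\nu)$. Start with the matrix $I$ on $Q$, and split its first entry into the values $\rho$ and $-\nu$. Leave unchanged the part where the entry is $-\nu$. On the other part split the second entry in the same way, and so on. After $N$ splittings we have the matrix $\rho I$ on the fraction $\theta^N$ of $Q$, up to an arbitrarily small error.

Each matrix $A$ left unchanged has one entry equal to $-\nu$, and its other entries are $1$ or $\rho$. Hence, if $\rho$ is close enough to $1$,
\[
M_\alpha(A)\le(1-(N-1)\alpha)(\mu\rho-\nu)\le2\varepsilon .
\]
Repeat the whole cycle on the part where the matrix is $\rho I$, with all matrices multiplied by $\rho$. Continue in this way for $J$ cycles.

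As $\rho\downarrow1$, the ratio $-\ln\theta^N/\ln\rho$ tends to $p_\varepsilon=N/(1+\nu)$, and $p_\varepsilon-p\ge\varepsilon/C$. In particular, $\theta^N\rho^p<1$ for $\rho$ close to $1$. For fixed $J$ the matrices $\cD u$ are bounded uniformly in the errors of the splittings. So, up to an arbitrarily small error, the integral (\ref{small}) divided by $|Q|$ is at most
\[
(2\varepsilon)^p\,\frac{1-\theta^N}{1-\theta^N\rho^p}+(\theta^N\rho^p)^J .
\]
As $\rho\downarrow1$ the first term tends to $(2\varepsilon)^pp_\varepsilon/(p_\varepsilon-p)\le C\varepsilon^{p-1}$. Since $p>1$, we make (\ref{small}) arbitrarily small by choosing first $\varepsilon$, then $\rho$, then $J$.

The matrix $\cD u$ is block diagonal, and the block diagonal part of a matrix in $\cA(N,\alpha)$ again belongs to $\cA(N,\alpha)$. Given $\eta>0$, a partition of unity therefore yields a smooth function $b=\diag(b_0,\widehat b)$ on $\R^N$ with values in $\cA(N,\alpha)$, constant outside a compact set, such that
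\[
b:\cD u\le M_\alpha(\cD u)+\eta .
\]
Let $y$ be the diffusion with $y(0)=0$, $f=0$, and $a=\widehat b/b_0$. It satisfies (\ref{parcl}). Let $\tau$ be its first exit time from the unit ball, and put
\[
\varphi=\big(\max\{M_\alpha(\cD u),0\}+\eta\big){\bf 1}_Q .
\]
We have $b_0\ge\alpha$, and $u=q$ near $\partial Q$. So It\^o's formula gives
\[
\alpha^{-1}\E\int_0^1\varphi\,dt\ge\E\int_0^{\tau\wedge1}b_0^{-1}\,b:\cD u\,dt=\E\,q(\tau\wedge1,y(\tau\wedge1))\ge\tfrac12 .
\]
Since $\|\varphi\|_{L_p}$ can be arbitrarily small, (\ref{kry}) fails. \epf

\subsection*{References}
\begingroup
\parindent0pt
\parskip3pt
[1] {\sc N. G. Dokuchaev}, Boundary value problems for functionals of It\^o processes, Theory Probab. Appl., 36 (1992), pp. 459--476.

[2] {\sc N. V. Krylov}, Controlled Diffusion Processes, Springer-Verlag, New York, 1980.

[3] {\sc E. B. Fabes and D. W. Stroock}, The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations, Duke Math. J., 51 (1984), pp. 997--1016.

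[4] {\sc X. Cabr\'e}, On the Alexandroff--Bakelman--Pucci estimate and the reversed H\"older inequality for solutions of elliptic and parabolic equations, Comm. Pure Appl. Math., 48 (1995), pp. 539--570.

[5] {\sc N. V. Krylov}, Stochastic It\^o equations and parabolic second-order equations with singular drift, arXiv:2605.03236 (2026).

[6] {\sc C. Pucci}, Operatori ellittici estremanti, Ann. Mat. Pura Appl. (4), 72 (1966), pp. 141--170.

[7] {\sc C. Pucci}, Limitazioni per soluzioni di equazioni ellittiche, Ann. Mat. Pura Appl. (4), 74 (1966), pp. 15--30.

[8] {\sc K. Astala, T. Iwaniec, and G. Martin}, Pucci's conjecture and the Alexandrov inequality for elliptic PDEs in the plane, J. Reine Angew. Math., 591 (2006), pp. 49--74.

[9] {\sc H.-J. Kuo and N. S. Trudinger}, New maximum principles for linear elliptic equations, Indiana Univ. Math. J., 56 (2007), pp. 2439--2452.

[10] {\sc N. S. Trudinger}, Remarks on the Pucci conjecture, Indiana Univ. Math. J., 69 (2020), pp. 109--118.

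[11] {\sc V. \v Sver\'ak}, New examples of quasiconvex functions, Arch. Rational Mech. Anal., 119 (1992), pp. 293--300.

[12] {\sc J.-P. Demailly}, Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie, Ann. Inst. Fourier, 35 (1985), pp. 189--229.

[13] {\sc K. Tso}, On an Aleksandrov--Bakel'man type maximum principle for second-order parabolic equations, Comm. Partial Differential Equations, 10 (1985), pp. 543--553.

[14] {\sc J. Milnor}, Morse Theory, Princeton University Press, Princeton, NJ, 1963.

[15] {\sc L. G\aa rding}, An inequality for hyperbolic polynomials, J. Math. Mech., 8 (1959), pp. 957--965.

[16] {\sc D. Faraco and X. Zhong}, Quasiconvex functions and Hessian equations, Arch. Ration. Mech. Anal., 168 (2003), pp. 245--252.

[17] {\sc D. L. Burkholder}, Boundary value problems and sharp inequalities for martingale transforms, Ann. Probab., 12 (1984), pp. 647--702.

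[18] {\sc A. Baernstein II and S. J. Montgomery-Smith}, Some conjectures about integral means of $\partial f$ and $\overline\partial f$, in Complex Analysis and Differential Equations (Uppsala, 1997), Uppsala University, Uppsala, 1999, pp. 92--109.

[19] {\sc N. S. Trudinger and X.-J. Wang}, Hessian measures II, Ann. of Math., 150 (1999), pp. 579--604.

[20] {\sc D. Faraco}, Milton's conjecture on the regularity of solutions to isotropic equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 20 (2003), pp. 889--909.
\par
\endgroup
\end{document}
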